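\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\les}{\lesssim}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bu}{\mathbf u}
\newcommand{\by}{\mathbf y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Nonlinear stability of relativistic stars]{Nonlinear asymptotic stability of Tolman--Oppenheimer--Volkoff stars with causal bulk viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

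\begin{abstract}
We study the vacuum free boundary problem for the spherically symmetric Einstein equations coupled to an Israel--Stewart fluid with bulk viscosity. If a static star strictly satisfies Chandrasekhar's linear stability criterion, then all small perturbations exist globally and converge exponentially, uniformly up to the surface, to a static star with the mass of the data. If Chandrasekhar's quadratic form takes a negative value, the star is nonlinearly unstable. Neither the gravitational field nor the viscosity is assumed small. The results cover polytropes with $1<\gamma\le2$ and the neutron stars of Oppenheimer and Volkoff.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation}
In general relativity, with units $G=c=1$, a spherical star at rest solves the Tolman--Oppenheimer--Volkoff (TOV) equations
\begin{equation}\label{tov}
\bar m'=4\pi x^2\bar\rho,\qquad \bar p\,'=-(\bar\rho+\bar p)\,\bar a,\qquad
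\bar a:=\frac{\bar m+4\pi x^3\bar p}{x(x-2\bar m)},\qquad \bar m(0)=0 .
\end{equation}
Here $x$ is the area radius, $\bar\rho$ the energy density and $\bar p=p(\bar\rho)$ the pressure. Our pressure laws are
\begin{equation}\label{eos}
p(\rho)=\rho^\gamma\hat p(\rho^{\gamma-1}),\quad 1<\gamma\le2,\quad 0<\hat p\in C^\infty([0,\infty)),\quad p'(\rho)>0\ \text{ for }\rho>0 .
\end{equation}
Examples are the \emph{polytropes}, where $\hat p$ is constant, and the \emph{ideal neutron gas} of \cite{OV}, where $\gamma=5/3$ and
\[
\rho=c\int_0^\xi y^2(1+y^2)^{1/2}dy,\qquad p=\frac c3\int_0^\xi y^4(1+y^2)^{-1/2}dy .
\]
The following facts are known; see \cite{RS,RR}.

\begin{proposition}\label{p:tov}
For each $\bar\rho(0)>0$, \eqref{tov} has a unique maximal solution with $\bar\rho>0$, on an interval $[0,\bar R)$. There $\bar\rho$ is decreasing and is a smooth function of $x^2$. If $\bar R<\infty$, which always holds for $\gamma>4/3$, then $\bar\rho(\bar R)=0$ and $\sup 2\bar m/x<1$.
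\end{proposition}

A solution with $\bar R<\infty$ is called a \emph{star}. We fix one and put
\[
I=(0,\bar R),\quad \bar\mu=\bar\rho+\bar p,\quad \bar\Gamma=(1-2\bar m/x)^{1/2},\quad
\bar N=\bar\Gamma(\bar R)\exp\Big(-\int_x^{\bar R}\bar a\,dy\Big).
\]
Chandrasekhar \cite{Ch} showed that its linear radial pulsations are governed by the form
\begin{equation}\label{Q}
\mathcal Q(z)=\int_I\frac{\bar N^3\bar\mu}{\bar\Gamma x^2}\Big\{p'(\bar\rho)\,z'^2-\Big(\bar a^2+\frac{4\bar a}{x}-\frac{8\pi\bar p}{\bar\Gamma^2}\Big)z^2\Big\}dx,
\end{equation}
defined for $z(0)=0$ and $\int_I x^{-2}\bar p\,z'^2dx<\infty$. We call the star \emph{strictly stable} if $\mathcal Q(z)>0$ for all $z\ne0$, and \emph{linearly unstable} if $\mathcal Q(z)<0$ for some $z$. A sufficient condition for strict stability is
\begin{equation}\label{suff}
3\bar\mu\,p''(\bar\rho)/p'(\bar\rho)>1+12p'(\bar\rho)+x\bar a\quad\text{on }I .
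\end{equation}
It holds at all small central densities when $\gamma>4/3$ (Lemma \ref{l:static}). For a large class of pressure laws, Had\v zi\'c and Lin \cite{HL} proved that the number of growing modes can be read off the mass--radius curve.

These are linear statements. Whether a strictly stable relativistic star survives small perturbations for all time is a basic open question, and little is known about it beyond the linear level; see the discussion in \cite{DHL}. For Newtonian stars with Navier--Stokes viscosity the question was answered by Luo, Xin and Zeng \cite{LXZ} for polytropes, and by Luo, Wang and Zeng \cite{LWZ} for general pressure laws including white dwarfs. In relativity parabolic viscosity violates causality. Its standard replacement is the hyperbolic theory of Israel and Stewart \cite{IS,BDN}, which has no smoothing effect and damps only one variable directly.

We prove that in this theory, with bulk viscosity, the sign of $\mathcal Q$ decides the nonlinear radial dynamics. We know of no earlier global existence theorem for general small radial perturbations of a TOV star.

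The key idea comes from \cite{LXZ,LWZ}; see in particular \cite[Lemma 2.4]{LWZ}. There the momentum equation is integrated inward from the vacuum boundary, and the result is read as a damped ordinary differential equation along each particle path. This turns decay in weak weighted norms into pointwise bounds up to the surface. Two further steps are needed here. First, we differentiate the relativistic momentum equation along the flow and obtain an exact nonlinear version of Chandrasekhar's pulsation equation, in which only decaying quantities are differentiated. Second, one integration no longer reaches $L^\infty$. We therefore iterate the argument through a finite scale of weighted spaces, spending one time derivative at each step. The same argument constructs the solution.

We do not treat non-radial perturbations, shear viscosity, heat conduction, or marginal stars, for which $\mathcal Q\ge0$ has a kernel. Our constants depend on the viscosity, so nothing is claimed for perfect fluids.

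\subsection{Formulation of the problem and main theorems}
Let $u$ be the four-velocity, $D=u^\alpha\nabla_\alpha$ and $\Theta=\nabla_\alpha u^\alpha$. The Einstein--Israel--Stewart system with bulk pressure $\Pi$ is (cf.\ \cite{BDN})
\[
G_{\alpha\beta}=8\pi(\mu\,u_\alpha u_\beta+P\,\mathbf g_{\alpha\beta}),\qquad \tau D\Pi+\Pi=-\zeta\Theta,\qquad P=p(\rho)+\Pi,\quad\mu=\rho+P .
\]
For the relaxation time and the bulk viscosity we assume
\begin{equation}\label{visc}
\tau=\hat\tau(\rho^{\gamma-1},\Pi/p),\qquad \zeta=p\,\hat\zeta(\rho^{\gamma-1},\Pi/p),
\end{equation}
with $\hat\tau,\hat\zeta$ smooth and positive near $[0,\infty)\times\{0\}$. Positive constants are allowed. The squared characteristic speed is $B/\mu$, where
\[
B=\mu\,p'(\rho)+\zeta/\tau ,
\]
and \eqref{visc} makes the two terms of $B$ comparable at the surface. The system is causal when $B\le\mu$ \cite{BDN}. We do not use this inequality, but if it is strict on the star it persists for our solutions.

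In comoving coordinates $(x,t)\in I\times[0,T]$ the metric is
\[
-N^2dt^2+\Gamma^{-2}r_x^2\,dx^2+r^2d\Omega^2,\qquad \Gamma^2=1+U^2-2m/r .
\]
Then $D=N^{-1}\pa_t$. With $\pa_r=r_x^{-1}\pa_x$ and
\[
\Theta=r^{-2}\pa_r(r^2U),\qquad a=\pa_r\ln N,\qquad g=m/r^2+4\pi rP,
\]
the equations take the form of Misner and Sharp \cite{MS}:
\begin{subequations}\label{ms}
\begin{align}
&Dr=U,\qquad Dm=-4\pi r^2PU,\qquad DU=\Gamma^2a-g,\label{ms-a}\\
&D\rho=-\mu\Theta,\qquad \tau D\Pi+\Pi=-\zeta\Theta,\label{ms-b}\\
&\pa_rP+\mu a=0,\qquad \pa_rm=4\pi r^2\rho,\label{ms-c}\\
&(r,m,U)|_{x=0}=0,\qquad(\rho,\Pi)|_{x=\bar R}=0,\qquad N(\bar R/2,t)=\bar N(\bar R/2),\label{ms-d}\\
&(r,\rho,U,\Pi)|_{t=0}=\big(R_0x/\bar R,\ \bar\rho e^{\xi_1},\ x\xi_2,\ \bar p\,\xi_3\big).\label{ms-e}
\end{align}
\end{subequations}
The last condition in \eqref{ms-d} normalizes $t$, and \eqref{ms-c} determines $m$ and $N$ initially. The free surface has area radius $R(t)=r(\bar R,t)$. The mass $m(\bar R,t)$ is constant, and the exterior is the Schwarzschild spacetime with this mass. The star is the solution with $r=x$ and $U=\Pi=0$. A bar always denotes the value of a quantity on the star.

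Put
\[
n=\frac1{\gamma-1}\ge1,\quad k=\lfloor n\rfloor+1,\quad K=k+2,\quad d=\bar R^2-x^2,\quad\pa_*=x^{-1}\pa_x ,
\]
and let $\cC^l_j$ be the space of $f\in C^l(I)$ with finite norm $\sum_{i\le l}\|d^{(i-j)_+}\pa_*^if\|_{L^\infty}$. The size of the data is
\[
\ve=|R_0-\bar R|+\|(\xi_1,\xi_2,\pa_*\xi_2,\xi_3)\|_{\cC^{K+1}_k}.
\]
It is finite whenever the $\xi_i$ are smooth functions of $x^2$ on $[0,\bar R^2]$. No compatibility condition is imposed.

With $J=r^2r_x/x^2$, we measure the perturbation by
\begin{equation}\label{unk}
\begin{gathered}
X=\Big(\ln\frac rx,\ \ln J,\ \ln\frac m{\bar m},\ \ln\frac\rho{\bar\rho}\Big),\qquad
\varpi=\frac{\Pi}{\bar\tau\bar B},\qquad v=\frac{r^2U}{x^3},\qquad\psi=\ln\frac N{\bar N},\\
\omega=\bar N Dv,\qquad\sigma=-\frac{DP}{\bar B},\qquad Z=(X,\varpi,v,\psi),\qquad Y=(\omega,\sigma),\qquad\bu=(Z,Y).
\end{gathered}
\end{equation}
A solution is \emph{regular} on $[0,T]$ if $\bu\in C^1(I\times[0,T])$ and $\bu$, $Z_t$, $\omega_t$, $d^{1/2}\sigma_t$ are bounded. Conditions \eqref{eos} and \eqref{visc} are assumed from now on.

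\begin{theorem}\label{t1}
Let the star be strictly stable. There are $\bar\ve,\lambda,C>0$ such that for $\ve\le\bar\ve$ problem \eqref{ms} has a unique solution on $I\times[0,\infty)$ that is regular on every $[0,T]$. For all $t\ge0$,
\[
\|(X,\psi)(t)\|_{L^\infty}\le C\ve,\qquad\|(v,\varpi,\omega,\sigma,Z_t)(t)\|_{L^\infty}\le C\ve e^{-\lambda t}.
\]
\end{theorem}

This gives asymptotic stability in the physical variables.

\begin{theorem}\label{t2}
In Theorem \ref{t1}, with $\bar\ve$ small enough, there is a star $(\rho_*,m_*)$ of radius $R_*$, with the mass of the data and $|\rho_*(0)-\bar\rho(0)|\le C\ve$, such that on $I\times[0,\infty)$
\begin{subequations}
\begin{align}
&C^{-1}(R(t)-r)\le\rho^{\gamma-1}\le C(R(t)-r),\qquad 2m/r\le1-C^{-1},\label{t2a}\\
&|R(t)-R_*|+|\rho^{\gamma-1}-\rho_*^{\gamma-1}(r)|+|m-m_*(r)|+\Big|\frac Ur\Big|+|\pa_rU|+\Big|\frac\Pi p\Big|\le C\ve e^{-\lambda t}.\label{t2b}
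\end{align}
\end{subequations}
Here $\rho_*$ and $m_*$ are extended as constants beyond $R_*$. If the data have mass $\bar m(\bar R)$, then $\rho_*=\bar\rho$.
\end{theorem}

By \eqref{t2a}, the surface remains a physical vacuum boundary and no trapped sphere forms. The hypothesis on the star is sharp, apart from the marginal case.

\begin{theorem}\label{t3}
Let the star be linearly unstable. There are $c,C>0$ and smooth data with arbitrarily small $\ve>0$ whose regular solution exists up to a time $T_\ve\le C|\ln\ve|$ and satisfies
\[
\int_I x^2\bar\rho\,U^2(x,T_\ve)\,dx\ge c .
\]
\end{theorem}

Since $U=0$ for every star, these solutions leave a fixed neighbourhood of the whole static family.

\subsection{Review of related results}
The linear theory of relativistic gaseous stars goes back to \cite{Ch,HTWW} and was made rigorous in \cite{Ma,HLR,HL}. For liquid stars see \cite{FS,HX}. Makino \cite{Ma} constructed solutions of the Einstein--Euler equations near a TOV star on finite time intervals. On Minkowski space, the physical vacuum problem for the relativistic Euler equations is locally well-posed \cite{DIT} and has global expanding solutions \cite{DHL}.

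Causality and local well-posedness of the Einstein--Israel--Stewart system away from vacuum are proved in \cite{BDN,Co}. Large solutions of the fluid equations can break down \cite{DHR}, while global existence near constant states is known for hyperbolic dissipative fluid theories on a flat background \cite{KNOR}. Zhong \cite{Z1,Z2} studies the Israel--Stewart equations with a physical vacuum boundary. The closest results on viscous relativistic stars are linear or numerical. Caballero and Yunes \cite{CY} obtain mode stability to first order in a small viscosity, radial spectra are computed in \cite{Me,KR}, and nonlinear evolutions are simulated in \cite{Sh}. For Newtonian viscous stars, Cheng, Lin and Wang \cite{CLW} showed that the linear criterion decides nonlinear radial stability.

Besides \cite{LXZ,LWZ}, we borrow three familiar devices. Estimating time derivatives first and recovering the rest by Hardy inequalities is standard for physical vacuum \cite{CS,LZ}. Existence through an artificial viscosity is as in \cite{CS}. Cross terms that spread a partial dissipation go back to \cite{SK}.

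\section{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}

We first reduce \eqref{ms} to a system for $\bu$, state two propositions about it, and deduce the theorems. Unless stated otherwise, constants in $\les$, $\simeq$ and $O(\cdot)$ do not depend on $\ve$, $T$ or the parameter $\kappa$ below.

\emph{The pulsation identity.} Put $W=DU$ and $S=-DP=B\Theta+\Pi/\tau$. Equations \eqref{ms-a} imply
\begin{equation}\label{comm}
D\pa_rF=\pa_rDF+aDF-(\pa_rU+aU)\pa_rF,\qquad D\Gamma^2=2\Gamma^2aU,\qquad\Gamma^2a=W+g .
\end{equation}
The equations for $Dr$ and $Dm$ give $Dg=-2mU/r^3-4\pi rS$. Hence
\[
Da=\Gamma^{-2}\big(DW-2mU/r^3-4\pi rS\big)-2a^2U .
\]
Let $\mathscr C=\pa_rP+\mu a$. Using \eqref{comm} with $F=P$, and $D\mu=-\mu\Theta-S$, we find
\[
D\mathscr C+(\pa_rU+aU)\mathscr C=-\pa_rS-2aS+\mu\big(Da+a^2U-2aU/r\big).
\]
Therefore \eqref{ms-a} and \eqref{ms-b} alone imply
\begin{equation}\label{id}
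D\mathscr C+(\pa_rU+aU)\mathscr C=\mu\Gamma^{-2}(DW-VU)-\pa_rS-\Upsilon S,
\end{equation}
where
\[
V=2m/r^3+\Gamma^2(a^2+2a/r),\qquad\Upsilon=2a+4\pi r\mu\Gamma^{-2}.
\]

\emph{The reduced system.} We now regard $\bu$ as the unknown. Through \eqref{unk} it determines $r$, $J$, $m$, $\rho$, $\Pi$, $U$, $N$, and hence $P,\mu,B,\Gamma,g$. We \emph{define}
\begin{equation}\label{alg}
\jmath=\frac{x^2J}{r^2},\quad S=\bar B\sigma,\quad\Theta=\frac{S-\Pi/\tau}B,\quad W=\frac{x^3\omega}{\bar Nr^2}-\frac{2U^2}r,\quad a=\frac{W+g}{\Gamma^2}.
\end{equation}
For a regular solution $\jmath=r_x$, and the other four quantities have their earlier meaning. Put
\[
\cA f=x^{-3}\int_0^xy^2f\,dy,\qquad\cA_0f=\int_{\bar R/2}^xyf\,dy .
\]
Every regular solution satisfies
\begin{subequations}\label{red}
\begin{align}
&X_t=N\Big(\frac Ur,\ \Theta+aU,\ -\frac{4\pi r^2PU}m,\ -\frac{\mu\Theta}\rho\Big),\qquad\varpi_t=-\frac{N(\Pi+\zeta\Theta)}{\tau\bar\tau\bar B},\label{red-a}\\
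&v=\cA(J\Theta),\qquad\psi=\cA_0\big((\jmath a-\bar a)/x\big),\label{red-b}\\
&\frac{x^3\omega_t}{r^2N\bar N}=\frac{\Gamma^2}{\mu}\Big(\frac{S_x}\jmath+\Upsilon S\Big)+\Big(V+\frac{6W}r+\frac{2U^2}{r^2}\Big)U,\label{red-c}\\
&(J\Theta)_t=x^{-2}(x^3e^\psi\omega)_x .\label{red-d}
\end{align}
\end{subequations}
Indeed, \eqref{red-c} says that the right side of \eqref{id} vanishes, because $D^2(r^2U)=r^2DW+6rUW+2U^3$. Equation \eqref{red-d} follows from $x^2J\Theta=(x^3v)_x$ and $v_t=e^\psi\omega$.

Set $\alpha=\bar\mu\bar N\bar\Gamma^{-3}\simeq d^n$, $\beta=\bar B\bar N^3\bar\Gamma^{-1}\simeq d^{n+1}$ and
\[
\cD_1\sigma=(x\alpha)^{-1}(\beta\sigma)_x,\qquad\cD_2\omega=x^{-2}(x^3\omega)_x,\qquad\cD Y=(\cD_1\sigma,\cD_2\omega).
\]
By \eqref{tov}, $(\ln(\bar N^3/\bar\Gamma))'=\bar\Upsilon$. Also $J\Theta=C_1\sigma-C_2\varpi$, where $C_1=J\bar B/B$ and $C_2=C_1\bar\tau/\tau$ depend only on $(x,X,\varpi)$. So \eqref{red-c} and \eqref{red-d} become
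\begin{equation}\label{sym}
MY_t=\cD Y+G,\qquad M=\operatorname{diag}(M_1,M_2),\quad M_1=\frac{x^2\jmath\mu\bar N\bar\Gamma^2}{r^2\bar\mu N\Gamma^2},\quad M_2=e^{-\psi}C_1,
\end{equation}
where
\begin{align*}
G_1&=N\bar NM_1\Big(V+\frac{6W}r+\frac{2U^2}{r^2}\Big)v+\frac{\bar N^2\bar\Gamma^2\bar B}{x\bar\mu}(\jmath\Upsilon-\bar\Upsilon)\sigma,\\
G_2&=x(\jmath a-\bar a)\omega+e^{-\psi}\big\{(C_2\varpi)_t-\sigma(C_1)_t\big\}.
\end{align*}
In $G_2$ the time derivatives are replaced by means of \eqref{red-a}.

Let $H_1=L^2(I,x^4\alpha\,dx)$ and $H_2=L^2(I,x^2\beta\,dx)$. We measure $\omega$ and $v$ in $H_1$, and $\sigma$ and $\varpi$ in $H_2$. The plain symbols $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to these spaces and their products. The operator $\cA:H_2\to H_1$ is Hilbert--Schmidt, since $\int_Ix^{-2}\alpha\int_0^xy^2\beta^{-1}dy\,dx<\infty$. Its adjoint is integration from the surface:
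\[
\cA^*f=\beta^{-1}\int_x^{\bar R}y\alpha f\,dy .
\]
The operator $\cT f=(\cA f_2,-\cA^*f_1)$ is skew-adjoint on $H=H_1\times H_2$. If $Y$ is bounded and $\cD Y\in H$, then $\cT\cD Y=Y$. Thus \eqref{sym} is the case $\kappa=0$ of
\begin{equation}\label{reg}
Y+\kappa(Y_t-\Xi)=\cT f,\qquad f:=MY_t-G .
\end{equation}
Here
\[
\Xi(t)=\chi(t)\sum_{j=0}^{K-1}\frac{t^j}{j!}Y_{j+1},
\]
where $\chi$ is smooth, equals $1$ near $0$ and vanishes for $t\ge1$, and $\bu_j=(Z_j,Y_j)$ is the value of $\pa_t^j\bu(0)$ computed formally from the data and \eqref{red}. We call \eqref{red-a}, \eqref{red-b}, \eqref{reg} with $\bu(0)=\bu_0$ \emph{problem} $(P_\kappa)$.

\emph{The norm.} Let $s=\frac23(k-n)$, so that
\begin{equation}\label{s}
0<s<1,\qquad k-2s<n<k-s .
\end{equation}
For integers $j,l\le K$, the norm $\|f\|_{j,l}$ of the space $E_{j,l}$ is the sum of
\[
\begin{cases}\|f\|_{L^\infty},&j\le K-3,\\ \|x^{1/2}f\|_{L^\infty},&j=K-2,\\ \|xf\|_{L^2},&j=K-1,\\ \|x^2f\|_{L^2},&j=K,\end{cases}
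\qquad\text{and}\qquad
\begin{cases}\|d^{(l-s)_+/2}f\|_{L^\infty},&l\le K-2,\\ \|d^{n/2}f\|_{L^2},&l=K-1,\\ \|d^{(n+1)/2}f\|_{L^2},&l=K,\end{cases}
\]
the first taken on $(0,\bar R/2)$ and the second on $(\bar R/2,\bar R)$. Thus $H_1=E_{K,K-1}$, $H_2=E_{K-1,K}$, and $E_{j,l}=L^\infty$ for $j\le1$, $l\le0$.

We treat two cases together, on a time interval $[0,T]$.
\begin{itemize}
\item[(S)] The star is strictly stable. We put $\Lambda(t)=e^{-\lambda t}$ and $\fa=\ve$.
\item[(U)] The star is linearly unstable and the data are those of Lemma \ref{l:data}. We put $\Lambda(t)=e^{-\lambda(T-t)}$ and $\fa=\|v(T)\|$.
\end{itemize}
Define
\begin{align*}
\fN(T)=\sup_{t\le T}\Big\{\|(X,\psi)\|_{L^\infty}+\frac1{\Lambda}\Big(&\|(v,\varpi)\|_{L^\infty}+\sum_{j=1}^K\|\pa_t^jZ\|_{j-1,j-1}\\
&+\sum_{j=0}^K\big(\|\pa_t^j\omega\|_{j,j-1}+\|\pa_t^j\sigma\|_{j-1,j}\big)\Big)\Big\}.
\end{align*}
This controls $\bu$, $Z_t$, $\omega_t$ and $d^{1/2}\sigma_t$ in $L^\infty$.

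\begin{proposition}\label{p:ap}
In case {\rm(S)} or {\rm(U)} there are $\lambda,\delta,\kappa_0,C_*>0$ with the following property. If $\ve$ is small, $0<\kappa\le\kappa_0$, and $\bu\in C^\infty([0,T];L^\infty)$ solves $(P_\kappa)$ with $\fN(T)\le\delta$, then
\[
\fN(T)\le C_*\fa,\qquad\ve\le C_*\fa\Lambda(0).
\]
\end{proposition}

\begin{proposition}\label{p:ex}
Let $\delta$ and $\ve$ be small enough.
\begin{itemize}
\item[(i)] For $\kappa>0$, problem $(P_\kappa)$ has a unique local solution, smooth in $t$ with values in $L^\infty$. It continues as long as $\|\bu\|_{L^\infty}\le\delta$, and $\|\pa_t^j\bu(0)\|_{L^\infty}\les\ve$ for $j\le K$.
\item[(ii)] Let $\kappa_i\to0$ and $T_i\to T\in(0,\infty)$, and suppose the solutions of $(P_{\kappa_i})$ have $\fN(T_i)\le\delta$. Then they converge in $C([0,T'];L^2_{\rm loc}(I))$, for each $T'<T$, to a regular solution of \eqref{ms} on $[0,T]$. It is the only regular solution with these data.
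\end{itemize}
\end{proposition}

\emph{Proof of Theorem \ref{t1}.} The function $\fN(T)$ is continuous and $\fN(0)\les\ve$. By Propositions \ref{p:ap} and \ref{p:ex}(i), for small $\ve$ and all $\kappa\in(0,\kappa_0]$ the solution of $(P_\kappa)$ is global with $\fN\le C_*\ve$. Proposition \ref{p:ex}(ii) gives the solution of \eqref{ms}. The bounds pass to the limit by weak-$*$ lower semicontinuity. \qed

\emph{Proof of Theorem \ref{t2}.} The bound on $X$ gives \eqref{t2a}. The bound on $Z_t$ gives a limit $X_\infty$ with $\|X-X_\infty\|_{L^\infty}\les\ve e^{-\lambda t}$. The corresponding $r_\infty$ has $r_\infty'\simeq1$. By \eqref{alg}, the quantities $U/r$, $\Theta$, $W$ and $\Pi/p$ are $O(\ve e^{-\lambda t})$. Let $t\to\infty$ in
\[
m=4\pi\int_0^xr^2\rho\,r_y\,dy,\qquad P=\int_x^{\bar R}\mu\Gamma^{-2}(W+g)\,r_y\,dy .
\]
We find that $(\rho_*,m_*)=(\rho_\infty,m_\infty)\circ r_\infty^{-1}$ is a star of radius $R_*=r_\infty(\bar R)$ with the conserved mass. By \eqref{tov}, $\rho_*^{\gamma-1}$ and $m_*$ are Lipschitz, uniformly in $\ve$. This gives \eqref{t2b}. The last assertion follows from Lemma \ref{l:static}(ii). \qed

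\emph{Proof of Theorem \ref{t3}.} Let $\fa_0=\delta/(2C_*)$ and $\ve\ll\fa_0$. By continuity and the two propositions, the solution of $(P_\kappa)$ exists with $\fN(T)\le\delta/2$ as long as $\|v\|\le\fa_0$. During that time $\ve e^{\lambda T}\le C_*\fa_0$. Hence $\|v(T_\kappa)\|=\fa_0$ at a first time $T_\kappa\les|\ln\ve|$. Since $v_t$ is uniformly bounded, $T_\kappa$ is bounded below. Take $\kappa_i\to0$ with $T_{\kappa_i}\to T_\ve$. The solution given by Proposition \ref{p:ex}(ii) has $\|v(T_\ve)\|=\fa_0$, and $\|v\|^2\simeq\int_Ix^2\bar\rho U^2dx$. \qed

After the preliminaries of Section \ref{s:pre}, Proposition \ref{p:ap} is proved in Sections \ref{s:low} and \ref{s:high}. Proposition \ref{p:ex} is proved in Section \ref{s:ex}, which does not use Proposition \ref{p:ap}.

\subsection{Preliminaries}\label{s:pre}
We begin with the product and Hardy inequalities.

\begin{lemma}\label{l:hardy}
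The spaces $E_{j,l}$ increase with $j$ and $l$. For nonnegative indices with $j+j'\le K$ and $l+l'\le K$,
\begin{equation}\label{prod}
\|f\tilde f\|_{j+j',l+l'}\les\|f\|_{j,l}\|\tilde f\|_{j',l'} .
\end{equation}
The following maps are bounded:
\begin{equation}\label{hardy}
\cA:E_{j,l}\to E_{j,l-2}\ \ (j<K),\qquad\cA^*:E_{j,l}\to E_{j-2,l}\ \ (l<K),\qquad\cA_0:E_{j,l}\to E_{j-2,l-2}.
\end{equation}
In particular, with $\mathbb E_l=E_{l,l-1}\times E_{l-1,l}$,
\begin{equation}\label{ladder}
\mathbb E_K=H,\qquad\mathbb E_0=L^\infty,\qquad\cT:\mathbb E_{l+1}\to\mathbb E_l\quad(0\le l<K).
\end{equation}
\end{lemma}

\begin{proof}
The inclusions follow from $k-s<n+1$.

For \eqref{prod} near the centre, one factor is bounded unless $K=4$ and $j=j'=2$. In that case the product is $O(x^{-1})$, which suffices. Near the surface we may assume $1\le l\le l'$. If $l'=K-1$, then $l=1$ and we use $|f|\les d^{-1/2}\|f\|_{j,l}$. Otherwise the product is $O(d^{-(l+l'-2s)/2})$. This suffices for $l+l'\le K-2$, and also for $l+l'\in\{K-1,K\}$ because $n>k-2s$.

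For \eqref{hardy}, consider first $x<\bar R/2$. We have $\cA f=\int_0^1\vartheta^2f(\vartheta x)d\vartheta$, and Minkowski's inequality shows that this preserves the norms with $j<K$. The integral $\int_x^{\bar R/2}y|f|dy$ is bounded for $j<K$ and is $O(x^{-1/2})$ for $j=K$.

For $x>\bar R/2$,
\[
|\cA^*f|\les\int_0^1\vartheta^n\,|f|\big(\bar R-\vartheta(\bar R-x)\big)\,d\vartheta .
\]
For $l<K$ this dilation has norm $O(\vartheta^{-(n+1)/2})$, so $\cA^*$ preserves these norms. Finally,
\[
\int_{\bar R/2}^x|f|\,dy\les d^{-(l-2-s)_+/2}\|f\|_{j,l}.
\]
For $l\le K-2$ this follows by integration, as $s$ is not an integer. For $l\ge K-1$ it follows from the Cauchy--Schwarz inequality and $1\le n<k-s$.
\end{proof}

Next we describe the coefficients. The spaces $\cC^l_j$, $j\ge0$, are algebras and are stable under composition with smooth functions. Note that $d^n\in\cC^l_{k-1}$ and $d^{n+1}\in\cC^l_k$ for all $l$. Let
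\[
h(\rho)=\int_0^\rho\frac{p'(\varrho)}{\varrho+p(\varrho)}\,d\varrho .
\]
By \eqref{eos}, $\rho/h^n$ and $p/h^{n+1}$ are smooth positive functions of $h$, up to $h=0$. Since $\bar h'=-\bar a$, we have $\bar h\simeq d$. We claim that
\begin{equation}\label{bg}
x^2,\quad\bar m/x^3,\quad\bar h/d,\quad d^{n+1}\quad\text{belong to }\cC^l_k\text{ for all }l .
\end{equation}
By Proposition \ref{p:tov} it suffices to work near $\bar R$, and the case $l=0$ is clear. If the claim holds for $l$, then $\bar\rho\in\cC^l_{k-1}$. By \eqref{tov}, $\bar m$ and $\bar p$ then lie in $\cC^{l+1}_k$, and hence so does $\bar a$. The formula $\bar h=(\bar R-x)\int_0^1\bar a(\bar R-\vartheta(\bar R-x))d\vartheta$ gives the claim for $l+1$.

We call $F(x,\bu)$ \emph{admissible} if it is a smooth function of the four quantities in \eqref{bg} and of $\bu$, for $|Z|$ small and all $Y$. By \eqref{eos} and \eqref{visc},
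\[
r/x,\quad\jmath,\quad m/x^3,\quad\Gamma,\quad N,\quad\tau,\quad(\rho,\mu)/d^n,\quad(p,P,\zeta,B)/d^{n+1}
\]
are positive admissible functions of $Z$. The functions $W/x$ and $a/x$ are admissible, affine in $\omega$, and independent of $\sigma$ and $\psi$. Inspection of \eqref{red-a} and \eqref{sym} now gives $M=M(Z)$, $M(0)=1$, and
\begin{equation}\label{struct}
\begin{aligned}
(X,\varpi)_t&=\Phi_0(Z)+\Phi_1(Z)\sigma+x^2\Phi_2(Z)\omega,\\
G_1&=A_1(Z,\omega)v+\big(dA_2(Z,\omega)+d^{n+1}A_3(Z)\big)\sigma,\\
G_2&=A_4(Z,\sigma)\sigma+A_5(Z,\sigma)\varpi+x^2A_6(\bu)\omega,\\
\varpi_t&=A_7(Z)\sigma+A_8(Z)\varpi,
\end{aligned}
\end{equation}
with admissible coefficients. The first line vanishes when $v=\varpi=\sigma=0$. Put
\[
b=\frac{\bar\zeta}{\bar\tau\bar B},\quad\nu=\frac{\bar N}{\bar\tau},\quad V_0=\bar N^2\bar V,\qquad\theta=\sigma-\varpi,\quad q=b\sigma+(1-b)\varpi .
\]
Then $b\simeq1-b\simeq\nu\simeq1$. At $\bu=0$ the coefficients are
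\[
A_1=V_0,\qquad A_2=A_3=A_6=0,\qquad A_4=A_7=-\nu b,\qquad A_5=A_8=-\nu(1-b).
\]
Hence a solution of $(P_\kappa)$ satisfies
\begin{equation}\label{split}
\begin{gathered}
M_1\omega_t=f_1+V_0\cA\theta+R_1,\qquad M_2\sigma_t=f_2-\nu q+R_2,\\
\varpi_t=-\nu q+R_3,\qquad v=\cA(\theta+R_4),
\end{gathered}
\end{equation}
where $R_2$, $R_3$, $R_4$ are $G_2$, $\varpi_t$, $J\Theta$ minus their linear parts, and $R_1=G_1-V_0v+V_0\cA R_4$.

\begin{lemma}\label{l:jets}
For small $\ve$ we have $\|\bu_j\|_{L^\infty}\les\ve$ for $j\le K$, and $\|\cD Y_j\|_{L^\infty}\les\ve$ for $j<K$.
\end{lemma}

\begin{proof}
We have $\pa_*:\cC^l_j\to\cC^{l-1}_{j-1}$ for $j\ge1$, and $d\pa_*:\cC^l_j\to\cC^{l-1}_j$. Also $d^{-n}\pa_*(d^{n+1}f)=d\pa_*f-2(n+1)f$. Therefore, for $j\le k$,
\[
\cD_1:\cC^l_j\to\cC^{l-1}_j,\qquad\cD_2:\cC^l_j\to\cC^{l-1}_{j-1}\ \ (j\ge1),\qquad\cA,\cA_0:\cC^l_j\to\cC^l_{j+1}.
\]
For $\cA$ we used $\pa_*^i\cA f=\int_0^1\vartheta^{2+2i}(\pa_*^if)(\vartheta x)d\vartheta$ near $0$, and $x^2\pa_*\cA f=f-3\cA f$ near $\bar R$.

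At $t=0$,
\[
m/x^3=4\pi J\cA\rho,\qquad a/x=-\pa_*P/(r_x\mu),\qquad\Theta=(3\xi_2+x^2\pa_*\xi_2)/r_x .
\]
So $\bu_0$ is a smooth function of the data with values in $\cC^K_k$, and it vanishes on the star. We claim that, with norms $O(\ve)$,
\[
Z_j,\ \omega_j\in\cC^{K-j}_{k-\lfloor j/2\rfloor},\qquad\sigma_j\in\cC^{K-j}_{k-\lceil j/2\rceil}\qquad(j\le K).
\]
The lower indices are nonnegative because $K\le2k$. Suppose this holds up to some $j<K$. Then $\bu_0,\dots,\bu_j$ lie in the algebra $\cC^{K-j}_{k-\lceil j/2\rceil}$. Apply $\pa_t^j$ to \eqref{red-a} and to $Y_t=M^{-1}(\cD Y+G)$. The mapping properties of $\cD_1$ and $\cD_2$ give the claim for $(X,\varpi,\omega,\sigma)_{j+1}$. Then \eqref{red-b} gives it for $(v,\psi)_{j+1}$.
\end{proof}

On $H_2$ let $L=(1-b)-\cA^*V_0\cA$. We have $(1-b)\bar B=\bar\mu p'(\bar\rho)$ and $\bar\Gamma^{-2}\bar V=\bar a^2+4\bar a/x-8\pi\bar p\bar\Gamma^{-2}$. Hence
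\[
\la L\theta,\theta\ra=\mathcal Q(x^3\cA\theta),
\]
and $\theta\mapsto x^3\cA\theta$ maps $H_2$ bijectively onto the domain of $\mathcal Q$. For $\by=(\omega,\sigma,\varpi)$ define the energy
\begin{equation}\label{en}
2\mathsf E(\by)=\|\omega\|^2+\la L\theta,\theta\ra+\la q/b,q\ra=\|Y\|^2+\la(b^{-1}-1)\varpi,\varpi\ra-\la V_0\cA\theta,\cA\theta\ra .
\end{equation}
The next two lemmas concern the sign of $L$. The link between zero modes and the mass in part (ii) is classical \cite{HTWW,HL}; we include a proof for our pressure laws.

\begin{lemma}\label{l:static}
{\rm(i)} Condition \eqref{suff} implies strict stability. It holds if $\gamma>4/3$ and $\bar\rho(0)$ is small.

{\rm(ii)} If the star is strictly stable, then no other star with central density close to $\bar\rho(0)$ has the same mass.
\end{lemma}

\begin{proof}
(i) Write $z=x^3w$. Then $z'^2\ge3x^2(x^3w^2)'$. We integrate by parts; the boundary terms vanish because $z^2=o(x^3)$ at $0$ and $z^2=O(d^{-n})$ at $\bar R$. This gives
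\[
\mathcal Q(z)\ge-\int_I\frac{\bar N^3}{\bar\Gamma}x^3w^2\Big\{3\big(\bar\mu p'(\bar\rho)\big)'+3\bar\Upsilon\bar\mu p'(\bar\rho)+x\bar\mu\bar\Gamma^{-2}\bar V\Big\}dx .
\]
Since $4\pi x^3\bar\rho\le3\bar m$, we have $\bar\Upsilon\le5\bar a$. Also $x\bar\Gamma^{-2}\bar V\le\bar a(4+x\bar a)$ and $\bar\rho'=-\bar\mu\bar a/p'$. So the expression in braces is at most $\bar\mu\bar a(1+12p'+x\bar a-3\bar\mu p''/p')$, which proves the first assertion.

As $\bar m/x^3$ decreases, $\bar h(0)\ge\int_0^x\bar m\,y^{-2}dy\ge\bar m/(2x)$. Thus the two sides of \eqref{suff} tend uniformly to $3(\gamma-1)$ and $1$ as $\bar\rho(0)\to0$.

(ii) Suppose that stars $(h_i,m_i)$ have mass $\bar m(\bar R)$ and that $0\ne e_i=h_i(0)-\bar h(0)\to0$. Extend $\rho$ and $p$ by zero for $h\le0$. They are Lipschitz in $h$ because $n\ge1$. Apply Gronwall's inequality to the integrated form of \eqref{tov}. It shows that $(h_i-\bar h)/e_i$ is bounded in $C^1([0,\bar R+1])$.

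Along a subsequence the difference quotients converge to a solution $(\dot h,\dot m)$ of the linearization of \eqref{tov} on $I$. Here $\dot h$ is bounded and
\[
\dot h(0)=1,\qquad\dot m'=4\pi x^2\bar\mu\dot h/p'(\bar\rho),\qquad\dot m(0)=\dot m(\bar R)=0 .
\]
Hence $|\dot m|\les x^3d^n$. Put $U=-\dot m/(4\pi x^2\bar N\bar\mu)=O(x)$. For a static quantity $F$ with variation $\dot F$, put $DF=\dot F/\bar N+U\bar F'$. Using $(\bar N\bar\mu)'=\bar N\bar\rho'$ we get
\[
Dr=U,\qquad Dm=-4\pi x^2\bar pU,\qquad D\rho=-\bar\mu\Theta,\qquad\text{where }\Theta=x^{-2}(x^2U)' .
\]
Moreover \eqref{comm} holds with $W=0$ and $\Gamma^2=1-2m/r$. These are all the relations used to derive \eqref{id}, and $\mathscr C=0$ for every star. Hence $\cD_1((1-b)\Theta)=-V_0\cA\Theta$.

Now $p'(\bar\rho)\Theta=\bar aU-\dot h/\bar N$ is bounded. So $\Theta\in H_2$, and $\beta\Theta$ vanishes at $\bar R$. Applying $\cA^*$ gives $L\Theta=0$. By strict stability $\Theta=0$, so $U=\dot h=0$. This contradicts $\dot h(0)=1$.
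\end{proof}

\begin{lemma}\label{l:data}
If the star is linearly unstable, there are $c_0>0$ and smooth data with arbitrarily small $\ve>0$ such that $\mathsf E(\by(0))\le-c_0\ve^2$.
\end{lemma}

\begin{proof}
Choose $\theta_0\in C_c^\infty(I)$ with $\la L\theta_0,\theta_0\ra<0$. For $\dot h\in C_c^\infty(I)$ and small $e>0$, take
\[
r=x,\qquad h=\bar h+e\dot h,\qquad U=e\,x\cA\theta_0,\qquad\Pi=-e\bar\zeta\theta_0 .
\]
Then $\ve\simeq e$. Up to $O(e^2)$ in $L^\infty$ we have $\theta=e\theta_0$, $q=0$ and $\omega=e\bar N\dot W/x$. Linearizing $W=-\Gamma^2P_x/\mu-g$ gives
\[
\dot W=-\bar\Gamma^2\dot h'-4\pi x\bar\mu\dot h-(2\bar a/x+x^{-2})\dot m+\varphi,\qquad\dot m=4\pi\int_0^x\frac{y^2\bar\mu\dot h}{p'(\bar\rho)}\,dy,
\]
where $\varphi\in C_c^\infty(I)$ depends only on $\theta_0$. By \eqref{en} it suffices to make $\int_Ix^2d^n\dot W^2dx$ arbitrarily small.

The equation $\dot W=0$ is a linear system of ordinary differential equations for $(\dot h,\dot m)$, with coefficients bounded up to $\bar R$. It has a smooth bounded solution that vanishes near $0$. Multiply this $\dot h$ by logarithmic cut-offs $\chi_i\in C_c^\infty([0,\bar R))$ with $0\le\chi_i\le1$, $\chi_i\to1$ pointwise and $\int_Id\,\chi_i'^2dx\to0$. The resulting $\dot W$ equals $-\bar\Gamma^2\chi_i'\dot h+o(1)$ in $L^2(I)$. Since $n\ge1$, the integral tends to zero.
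\end{proof}

\subsection{Lower-order estimates}\label{s:low}
Relaxation damps only $q$. Lemma \ref{l:lin} spreads this damping to the other variables. Its term $I_2$ plays the part of the multiplier $r^3-x^3$ in \cite{LXZ,LWZ}.

\begin{lemma}\label{l:lin}
Let $\mathcal V$ be $V_0$ or $0$, and in this lemma define $L$ and $\mathsf E$ with $\mathcal V$ in place of $V_0$. For each small $\eta>0$ there are $c,C,\delta_0>0$ with the following property. Suppose that $\by\in C^1([0,T];L^\infty)$ satisfies
\begin{gather*}
M_1\omega_t=f_1+\mathcal V\cA\theta+F_1,\qquad M_2\sigma_t=f_2-\nu q+F_2,\qquad\varpi_t=-\nu q+F_3,\\
\cT f=Y+\kappa(Y_t-F_0),\qquad|M-1|+|M_t|+\kappa\le\delta_0 .
\end{gather*}
Put $F=(F_1,F_2,F_3)$ and $\mathcal F=\|F\|^2+\kappa\|F_0\|^2$. Then there are functions $\cL_1(t),\cL_2(t)$ with $|\cL_i-\mathsf E(\by)|\le\eta^{1/2}\|\by\|^2$ such that
\begin{subequations}
\begin{align}
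&\cL_1'+c\|\by\|^2\le C\mathcal F\quad\text{and}\quad\cL_1\simeq\|\by\|^2\qquad\text{if }L>0,\label{lin-a}\\
&\cL_2'+c\|\by\|^2\le2\eta^2\cL_2+C\mathcal F\qquad\text{in all cases}.\label{lin-b}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
\emph{Step 1. The case $M=1$, $F=0$, $\kappa=0$.} Here $\la f,Y\ra=0$, $\cA f_2=\omega$ and $\cA^*f_1=-\sigma$. Since $\sigma=(1-b)\theta+q$, we obtain
\[
\cA\theta_t=\omega,\qquad\cA(q/b)_t=\omega-\cA(\nu q/b),\qquad\cA^*\omega_t=-L\theta-q,\qquad\mathsf E'=-\la\nu q/b,q\ra .
\]
Define
\[
I_1=-\la\cA^*\omega,q/b\ra,\qquad I_2=\la\cA^*\omega,(1-b)^{-1}L\theta\ra=\la\omega,\mathcal B\cA\theta\ra,\qquad I_3=\|\cA\theta\|^2,
\]
where $\mathcal B=1-\cA(1-b)^{-1}\cA^*\mathcal V$ is bounded on $H_1$. Then
\begin{align*}
I_1'&=-\|\omega\|^2+\la L\theta+q,q/b\ra+\la\omega,\cA(\nu q/b)\ra,\\
I_2'&=-\la L\theta+q,(1-b)^{-1}L\theta\ra+\la\omega,\mathcal B\omega\ra,\qquad I_3'=2\la\omega,\cA\theta\ra .
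\end{align*}
Let $\mathsf D=\|\omega\|^2+\|L\theta\|^2+\|q\|^2$. For a small fixed $c_1>0$ we get $(I_1+c_1I_2)'\le-c_2\mathsf D+C\|q\|^2$ with $c_2>0$. Put
\[
\cL_1=\mathsf E+\eta(I_1+c_1I_2),\qquad\cL_2=\cL_1+\eta^4I_3 .
\]
For small $\eta$ we have $\cL_1'\le-c_2\eta\mathsf D$.

The operator $L$ is a compact self-adjoint perturbation of $1-b\simeq1$. So $0$ is not an accumulation point of its spectrum, and $|\la L\theta,\theta\ra|\les\|L\theta\|^2$. Therefore
\[
|\cL_1|\les\mathsf D,\qquad\|\by\|^2\les\mathsf D+I_3 .
\]
If $L>0$, then $L$ is coercive and $\mathsf D\simeq\mathsf E\simeq\|\by\|^2$. This gives \eqref{lin-a}. In general, $\eta^4|I_3'|\le\eta^2\|\omega\|^2+\eta^6I_3$, so
\[
\cL_2'-2\eta^2\cL_2\le-(c_2\eta-C\eta^2)\mathsf D-\eta^6I_3 .
\]
This gives \eqref{lin-b}. All the derivatives above are bounded quadratic forms in $\by$, and the inequalities between these forms hold for every $\by$.

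\emph{Step 2. The general case.} Write each form of Step 1 as $\frac12\|Y\|^2+\frac12\la(b^{-1}-1)\varpi,\varpi\ra+\mathcal K_i(Y,\varpi)$, and redefine
\[
\cL_i=\tfrac12\la MY,Y\ra+\tfrac12\la(b^{-1}-1)\varpi,\varpi\ra+\mathcal K_i(MY,\varpi).
\]
This changes its value by $O(\delta_0\|\by\|^2)$.

In the derivative of the first two terms, $f$ occurs only through $\la f,Y\ra$. Since $\cT$ is skew-adjoint and $\|f-MY_t\|\les\|\by\|+\|F\|$,
\[
\la f,Y\ra=-\kappa\la f,Y_t-F_0\ra\le-\tfrac\kappa2\|Y_t\|^2+C\kappa\|\by\|^2+C\mathcal F .
\]
The form $\mathcal K_i$ is a combination of $\la\mathcal V\cA\theta,\cA\theta\ra$, $I_1$, $I_2$ and $I_3$. In the direction $(f_1,f_2,0)$, both $\theta$ and $q/b$ vary by $f_2$. So the differential of $\mathcal K_i$ in this direction depends on $f$ only through $\cA f_2$ and $\cA^*f_1$, and is a bounded bilinear form in $(MY,\varpi)$ and $\cT f$.

Substitute $\cT f=Y+\kappa(Y_t-F_0)$. Then $\cL_i'$ is the sum of the quadratic form found in Step 1, the term $\la f,Y\ra$, and an error bounded by
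\[
C\|\by\|\big(\delta_0\|\by\|+\|F\|+\kappa\|Y_t\|+\kappa\|F_0\|\big).
\]
Young's inequality finishes the proof when $\delta_0$ is small in terms of $\eta$.
\end{proof}

For $\mathcal V=0$ we have $L=1-b>0$, so \eqref{lin-a} applies to every star. We fix $\eta$ in \eqref{lin-a} once and for all. The rate $\lambda$ will be small compared with the resulting decay rates and with $\inf\nu(1-b)$. After that, $\delta$ and $\kappa_0$ are chosen small. Until the end of Section \ref{s:high}, $\bu$ is as in Proposition \ref{p:ap} and $\fN=\fN(T)$.

\begin{lemma}\label{l:low}
We have $\ve\les\fa\Lambda(0)$, and $\|\by(t)\|\les\fa\Lambda(t)$ on $[0,T]$.
\end{lemma}

\begin{proof}
Multiplication by $d$ maps $H_2$ to $H_1$, and multiplication by $x^2$ maps $H_1$ to $H_2$. Hence \eqref{struct} and \eqref{split} give
\[
\|(R_1,R_2,R_3)\|+\|v-\cA\theta\|\les\delta\|\by\| .
\]
Also $|M-1|+|M_t|\les\delta$. By Lemma \ref{l:jets}, $\|\Xi\|\les\ve\mathbf 1_{t\le1}$. Apply Lemma \ref{l:lin} with $\mathcal V=V_0$, $F_i=R_i$ and $F_0=\Xi$, and absorb $\|F\|^2$ on the left. In case (S), \eqref{lin-a} gives the result.

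In case (U), use \eqref{lin-b} with $\eta$ so small that $\cL_2(0)\le-c_0\ve^2/2$, and put $\lambda=\eta^2$. Integrating $e^{-2\lambda t}$ times \eqref{lin-b}, we get for small $\kappa_0$
\[
\ve^2+\int_0^Te^{-2\lambda t}\|\by\|^2dt\les-e^{-2\lambda T}\cL_2(T)\les e^{-2\lambda T}\|v(T)\|^2 .
\]
The last step uses $\cL_2\ge-C\|v\|^2$, which follows from \eqref{en} for small $\eta$ and $\delta$.

Now apply \eqref{lin-a} with $\mathcal V=0$, moving $V_0\cA\theta$ into $F_1$. It gives $\cL_1'\les\|\by\|^2+\ve^2\mathbf 1_{t\le1}$. Hence
\[
e^{-2\lambda t}\|\by(t)\|^2\les\ve^2+\int_0^te^{-2\lambda t'}\|\by\|^2dt'\les e^{-2\lambda T}\fa^2 .\qedhere
\]
\end{proof}

\subsection{Higher-order estimates}\label{s:high}
The sign of $\mathcal Q$ plays no further role. We write $F^{(j)}=\pa_t^jF$.

\begin{lemma}\label{l:high}
We have $\fN\les\fa+\fN^2$.
\end{lemma}

For small $\delta$, Lemmas \ref{l:low} and \ref{l:high} prove Proposition \ref{p:ap}.

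\begin{proof}
Put $\fa_1=\fa+\fN^2$. By Proposition \ref{p:ex}(i) and Lemmas \ref{l:jets} and \ref{l:low},
\begin{equation}\label{init}
\|\bu^{(j)}(0)\|_{L^\infty}\les\fa\Lambda(0),\qquad\|\Xi^{(j)}(t)\|_{L^\infty}\les\fa\Lambda(t)\qquad(j\le K).
\end{equation}
We shall also use $\Lambda\le1$ and $\Lambda(t')\le e^{\lambda|t-t'|}\Lambda(t)$.

\emph{Step 1. Nonlinear terms.} For admissible $F$, let $F^\sharp$ be $F$ minus its first-order Taylor polynomial at $\bu=0$. We claim that
\begin{equation}\label{nl}
\|\pa_t^jF^\sharp\|_{j,j}\les\fN^2\Lambda\qquad(1\le j\le K),
\end{equation}
where the first index can be lowered by one if $F$ is independent of $\omega$, and the second if $F$ is independent of $\sigma$.

Indeed, $\pa_t^jF^\sharp$ is the sum of $O(|\bu|)\bu^{(j)}$ and of bounded multiples of products $\bu^{(j_1)}\cdots\bu^{(j_i)}$ with $i\ge2$ and positive orders adding up to $j$. The claim follows from \eqref{prod} and the definition of $\fN$. If $F$ vanishes for $(v,\varpi,Y)=0$, then \eqref{nl} also holds for $j=0$.

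Apply this to \eqref{struct}. Using \eqref{hardy}, $dE_{K,K}\subset H_1$ and $x^2E_{K,K}\subset H_2$, we get for $0\le j\le K$
\begin{equation}\label{R}
\|R_1^{(j)}\|_{H_1}+\|R_2^{(j)}\|_{H_2}+\|(R_1,R_2)^{(j)}\|_{j,j}+\|(R_3,R_4)^{(j)}\|_{j-1,j}\les\fN^2\Lambda .
\end{equation}
As $M$ depends only on $Z$, we have $\|M^{(i)}\|_{i-1,i-1}\les\fN$ for $1\le i\le K$. By \eqref{prod},
\begin{equation}\label{cm}
\big\|[\pa_t^j,M]Y_t\big\|_{\mathbb E_j}\les\sum_{i=1}^j\|M^{(i)}\|_{i-1,i-1}\|Y^{(j+1-i)}\|_{\mathbb E_{j+1-i}}\les\fN^2\Lambda\qquad(j\le K).
\end{equation}

\emph{Step 2. Time derivatives in the energy space.} We show that
\begin{equation}\label{top}
\|\by^{(j)}\|\les\fa_1\Lambda\qquad(0\le j\le K).
\end{equation}
The case $j=0$ is Lemma \ref{l:low}. For $j\ge1$, apply $\pa_t^j$ to \eqref{split} and \eqref{reg}. Then $\by^{(j)}$ satisfies the system of Lemma \ref{l:lin} with $\mathcal V=0$ and $F_0=\Xi^{(j)}$. By \eqref{R} and \eqref{cm},
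\[
\|F\|\les\|\cA\theta^{(j)}\|+\fN^2\Lambda .
\]
From \eqref{split} and \eqref{reg},
\[
\cA\theta_t=\omega+\kappa(\omega_t-\Xi_1)+\cA\big(R_2-R_3-(M_2-1)\sigma_t\big).
\]
Differentiating $j-1$ times gives $\|F\|\les\|\by^{(j-1)}\|+\kappa\|\by^{(j)}\|+\fa_1\Lambda$. The middle term is absorbed in \eqref{lin-a} for small $\kappa_0$. Gronwall's inequality, \eqref{init} and induction on $j$ prove \eqref{top}.

\emph{Step 3. Descent to $L^\infty$.} For $0\le l\le K$ let
\[
\mathcal P_l=\sup_{t\le T}\Lambda^{-1}\sum_{j\le l}\big(\|Y^{(j)}\|_{\mathbb E_l}+\|\varpi^{(j)}\|_{l-1,l}\big).
\]
By \eqref{top}, $\mathcal P_K\les\fa_1$. Let $j\le l<K$. Solve \eqref{split} for $f$ and use \eqref{hardy}, \eqref{R} and \eqref{cm}. This gives
\[
\|f^{(j)}\|_{\mathbb E_{l+1}}\les(\mathcal P_{l+1}+\fN^2)\Lambda .
\]
By \eqref{ladder}, $\cT f^{(j)}$ obeys the same bound in $\mathbb E_l$.

For each fixed $x$ we now have the two damped equations
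\begin{align*}
\kappa\,\pa_tY^{(j)}+Y^{(j)}&=\cT f^{(j)}+\kappa\,\Xi^{(j)},\\
\pa_t\varpi^{(j)}+\nu(1-b)\varpi^{(j)}&=-\nu b\,\sigma^{(j)}+R_3^{(j)} .
\end{align*}
For $\kappa\lambda\le1/2$ we have $\kappa^{-1}\int_0^te^{-(t-t')/\kappa}\Lambda(t')dt'\le2\Lambda(t)$. So Duhamel's formula and \eqref{init} give
\[
\|Y^{(j)}\|_{\mathbb E_l}\les(\mathcal P_{l+1}+\fa_1)\Lambda,
\]
uniformly in $\kappa$. Since $\nu(1-b)\ge2\lambda$, the second equation and \eqref{R} give the same bound for $\|\varpi^{(j)}\|_{l-1,l}$. Thus $\mathcal P_l\les\mathcal P_{l+1}+\fa_1$, and
\begin{equation}\label{Pl}
\mathcal P_l\les\fa_1\qquad(0\le l\le K).
\end{equation}

\emph{Step 4. The variables $Z$.} From $v=\cA(\theta+R_4)$, together with \eqref{hardy}, \eqref{R} and \eqref{Pl},
\[
\|v^{(j)}\|_{j-1,j-2}\les\fa_1\Lambda\qquad(0\le j\le K).
\]
The linear part of $(X,\varpi)_t$ involves only $v$, $\varpi$ and $\sigma$. So \eqref{nl} and \eqref{Pl} give
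\[
\|(X,\varpi)^{(j)}\|_{j-1,j-1}\les\fa_1\Lambda\qquad(1\le j\le K).
\]
Integrating the case $j=1$ and using $\int_0^T\Lambda\,dt\le1/\lambda$, we get $\|X\|_{L^\infty}\les\fa_1$.

Finally, $\psi=\cA_0F$, where $F$ is an admissible function of $(X,\varpi,v,\omega)$ that vanishes at $0$. Hence $\|\psi\|_{L^\infty}\les\fa_1$. By \eqref{hardy}, \eqref{nl} and the bounds just obtained,
\[
\|\psi^{(j)}\|_{j-2,j-2}\les\|F^{(j)}\|_{j,j}\les\fa_1\Lambda\qquad(1\le j\le K).
\]
Every term of $\fN$ is now bounded by a multiple of $\fa_1$.
\end{proof}

\subsection{Construction of the solution}\label{s:ex}
We prove Proposition \ref{p:ex} in four steps.

\emph{Step 1. Solvability for $\kappa>0$.} By \eqref{red-b}, $v$ and then $\psi$ are explicit smooth functions of $(X,\varpi,Y)\in L^\infty$ near $0$. Equation \eqref{reg} reads
\[
(\cT M-\kappa)Y_t=Y-\kappa\Xi+\cT G .
\]
The operator $\cT M$ is skew-adjoint for the scalar product $\la M\cdot,\cdot\ra$. So $\cT M-\kappa$ is invertible on $H$.

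Suppose $(\cT M-\kappa)w=\varphi\in L^\infty$. Then $\kappa w=\cT Mw-\varphi$, and \eqref{ladder} gives successively $w\in\mathbb E_{K-1},\dots,\mathbb E_0$. Hence $\cT M-\kappa$ is invertible on $L^\infty$, with a bound depending only on $\kappa$ while $|M-1|\le1/2$.

Thus $(P_\kappa)$ is an ordinary differential equation in $L^\infty$, whose vector field is smooth and bounded on a fixed ball. This gives existence, uniqueness and continuation.

We claim that $\pa_t^j\bu(0)=\bu_j$ for $j\le K$. Suppose this holds up to some $j<K$, and differentiate \eqref{reg} $j$ times at $t=0$. The resulting equation for $\pa_t^{j+1}Y(0)$ has a unique solution. It is solved by $Y_{j+1}$, because $\Xi^{(j)}(0)=Y_{j+1}$ and $\cT\cD Y_j=Y_j$. Then \eqref{red-a} and \eqref{red-b} give $\pa_t^{j+1}Z(0)=Z_{j+1}$. Lemma \ref{l:jets} now completes the proof of (i).

\emph{Step 2. Differences.} Consider solutions of $(P_\kappa)$ and $(P_{\kappa'})$ on $[0,T]$, with $0\le\kappa,\kappa'\le1$ and the same data. Assume that $Z$ is small and that $\bu,Z_t,\omega_t,d^{1/2}\sigma_t$ are bounded. In this step constants may depend on $T$ and on these bounds.

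Write $\Delta$ for differences, and put
\[
H_0=L^2(I,x^2d^ndx)=E_{K-1,K-1},\qquad\mathcal R=\|\Delta Y\|+\|\Delta Z\|_{H_0},\qquad\hat\kappa=\kappa+\kappa' .
\]
We have $H_0\subset H_1$ and $d^{-1/2}H_0=H_2$. So \eqref{struct} and \eqref{reg} give
\begin{equation}\label{diff}
\|\Delta f-M\Delta Y_t\|\les\mathcal R,\qquad\|\Delta Y-\cT\Delta f\|_{H_0}\les\hat\kappa,\qquad\|\Delta f\|\les1 .
\end{equation}
Hence $|\la\Delta f,\Delta Y\ra|\les\hat\kappa$, and
\[
\|\Delta Y(t)\|^2\les\hat\kappa+\int_0^t\mathcal R^2dt' .
\]

The energy controls $\Delta\sigma$ only in $H_2$, but its time integral $\Sigma=\int_0^t\Delta\sigma\,dt'$ is better. Use \eqref{diff}, the boundedness of $\cA^*:H_1\to H_0$, and an integration by parts in time:
\[
\|\Sigma(t)\|_{H_0}\les\hat\kappa+\Big\|\int_0^t\Delta f_1\,dt'\Big\|\les\hat\kappa+\|\Delta\omega(t)\|+\int_0^t\mathcal R\,dt' .
\]
By \eqref{struct},
\[
\Delta(X,\varpi)_t=\Phi_1(Z)\Sigma_t+O(|\Delta Z|+x^2|\Delta\omega|).
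\]
Since $Z_t$ is bounded, another integration by parts in time shows that $\|\Delta(X,\varpi)(t)\|_{H_0}$ obeys the same bound as $\|\Sigma(t)\|_{H_0}$. By \eqref{red-b} and \eqref{hardy},
\[
\|\Delta(v,\psi)\|_{H_0}\les\|\Delta Y\|+\|\Delta(X,\varpi)\|_{H_0}.
\]
Altogether $\mathcal R^2\les\hat\kappa+\int_0^t\mathcal R^2dt'$, so $\mathcal R^2\les\hat\kappa$.

This proves the convergence in (ii). It also proves uniqueness. Indeed, every regular solution solves $(P_0)$, and its $Z$ stays small for a short time after any instant at which it agrees with the limit.

\emph{Step 3. Regularity of the limit.} The approximations converge boundedly in measure, and their time derivatives converge weakly-$*$. So the limit solves $(P_0)$ and inherits the bounds in $\fN$.

In particular $f$, $J\Theta$ and $(\jmath a-\bar a)/x$ have two bounded time derivatives with values in $H$, $H_2$ and $H_1$, respectively. By $Y=\cT f$ and \eqref{red-b}, the functions $Y,v,\psi$ and their first time derivatives are continuous on $I\times[0,T]$.

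Now \eqref{red-a} is an ordinary differential equation for $(X,\varpi)$ that depends continuously on the parameter $x$. So $(X,\varpi)$ is continuous, and hence so are $f$, $Y_x$, $v_x$ and $\psi_x$. The dependence on the parameter is then $C^1$. We conclude that $\bu\in C^1(I\times[0,T])$ and that \eqref{red} holds classically.

\emph{Step 4. Return to the Einstein equations.} By \eqref{red-b}, $N_x=N\jmath a$ and $(r^2U)_x=x^2J\Theta$. With \eqref{red-a} this gives
\[
\pa_t(r^2r_x)=(Nr^2U)_x=Nx^2J(\Theta+aU)=\pa_t(x^2J).
\]
Hence $r_x=\jmath$, so that $a=\pa_r\ln N$ and $\Theta=r^{-2}\pa_r(r^2U)$.

Integrating \eqref{red-d} from the centre gives $v_t=e^\psi\omega$, which means $DU=W$. Therefore \eqref{ms-a} and \eqref{ms-b} hold, and $DP=-S$.

Since $P_t$ and $r_t$ are $C^1$, identity \eqref{id} applies. Its right side vanishes by \eqref{red-c}, and $\mathscr C=0$ initially. So $\mathscr C=0$ for all times. Finally,
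\[
\pa_t\big(m_x-4\pi r^2r_x\rho\big)=-4\pi Nr^2Ur_x\,\mathscr C=0,
\]
which gives the second equation in \eqref{ms-c}. The conditions \eqref{ms-d} follow from the boundedness of $\bu$ and the formula for $\psi$. This completes the proof of Proposition \ref{p:ex}. \qed

\end{document}
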